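\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Asymptotic stability for the Hartree atom]{Asymptotic stability of small ground states \\ in the Hartree equation with the Coulomb potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small ground states of the time-dependent Hartree equation of an atom are shown to be asymptotically stable under radial perturbations in the energy space. The linear part has infinitely many eigenvalues and the nonlinearity is of long range. No spectral or genericity assumption is made. The proof combines a Mizumachi estimate for time-dependent Coulomb tails with a verification of the Fermi golden rule for all excited radial states of hydrogen and for their accumulation point.
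\end{abstract}

\maketitle

\section{Introduction}

There is a detailed stability theory for ground states of nonlinear Schr\"odinger equations whose linear part is of short range. The case of a single bound state was treated in \cite{SW90,GNT} and, on the line, in \cite{Mizum}. Additional bound states give rise to internal modes, which lose energy to the continuous spectrum by the nonlinear Fermi golden rule \cite{Sigal,BP}. Under nondegeneracy assumptions, this mechanism leads to asymptotic stability for one mode \cite{TY,SW04} and for finitely many modes \cite{GW,Cuc,CM}.

The Hartree equation of an atom lies outside this theory. Global well-posedness \cite{CG}, existence of ground states \cite{LS}, and their orbital stability \cite{CL} are classical. Time decay and modified scattering have been studied for solutions without a bound part \cite{HO,Xie}. For an attractive nucleus, Lenzmann and Lewin \cite{LL} conjectured that every weak limit of a solution as $t\to\infty$ is a stationary state, and they bounded the time average of the mass that stays near the nucleus. To our knowledge, the conjecture has been open even for radial data near the ground state.

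There are three obstacles. The Coulomb operator has infinitely many eigenvalues, and the damping rates of the corresponding modes tend to zero. Its propagator decays locally only like $t^{-1}$ on the continuous spectrum \cite{FS}; see \cite{GJZ} for sharp dispersive estimates. Finally, the perturbation generates its own long-range potential, which need not decay in time.

We prove that the ground state is asymptotically stable under radial perturbations in $H^1$ if the ratio of the mass to the nuclear charge is small (Theorem \ref{main}). In particular, the conjecture of \cite{LL} holds for these data. We know of no earlier theorem on asymptotic stability in the presence of infinitely many internal modes. Nonradial perturbations and ground states of large mass are not covered.

The starting point is the method used by Pelinovsky and Stefanov \cite{PS} for gap solitons of the Dirac equation, following Mizumachi \cite{Mizum}. They dispense with pointwise decay in time. Instead, they bound the remainder in $L^\infty_xL^2_t$ by the source in $L^1_xL^2_t$, using Plancherel's theorem in time and an ordinary differential equation in space, and they deduce the $L^4_t$ bound from this estimate. We follow the same order. Here the $L^\infty_rL^2_t$ estimate holds only at positive time frequencies, but at those frequencies it survives a time-dependent Coulomb tail. It limits the total radiation, and hence the quadratic source of that radiation. This gives a local $L^4_t$ bound for the whole remainder, without any equations for the individual modes.

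Other ingredients also have precedents. The energy in the radial variable goes back to Kato \cite{Kato}. Virial identities were applied to internal modes in \cite{KMM}, and they are combined with smoothing estimates in the method described in \cite{CDM}. The reduction to a linear Liouville theorem is in the spirit of \cite{MM}, the use of the extreme point of a time spectrum is in the spirit of \cite{KK}, and the last step is a propagation estimate of the type of \cite{SS}.

Sections 2 and 3 present the equation and its small ground states. In Section 4 we derive the modulation equations and state the theorem. The Fermi golden rule and the Liouville theorem are proved in Section 5, and the Morawetz and Mizumachi estimates in Section 6. Section 7 completes the proof.

The following notations are used throughout. Function spaces refer to $r\in(0,\infty)$ unless stated otherwise, and $H^1$ includes the Dirichlet condition at $r=0$. We put $\la r\ra=(1+r^2)^{1/2}$, $\la f,g\ra=\int\bar fg\,dr$, and
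$$
\|f\|_{L^2_k}=\|\la r\ra^kf\|_{L^2},\qquad \|f\|_{H^1_k}=\|\la r\ra^kf\|_{H^1},\qquad \|f\|_{\cX}=\|e^{r/5}f\|_{L^2}.
$$
We write $D=i\p_t$, so that $\chi(D)e^{-iEt}=\chi(E)e^{-iEt}$. The time spectrum of a function is the support of its Fourier transform in the variable $E$. Sums over $R$ and $R'$ run over powers of two. We fix a smooth nondecreasing function $\zeta$ such that $\zeta=0$ on $(-\infty,1]$, $\zeta=1$ on $[2,\infty)$, and $\sqrt{\zeta'}$ is smooth. The letter $C$ stands for positive constants that do not depend on the solution.

\section{The Hartree equation}

We study the equation
\begin{equation}\label{hartree}
iu_t=-\Delta u-\frac{2}{|x|}u+\kappa\left(\frac1{|x|}*|u|^2\right)u,\qquad x\in\R^3,\quad \kappa=\pm1.
\end{equation}
The atomic case is $\kappa=1$. The equation with potential $-Z/|x|$ and mass $N$ reduces to \eqref{hartree} with mass $2N/Z$ by scaling. Thus small solutions describe ions with a large nuclear charge.

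For radial $u$ we set $w=\sqrt{4\pi}\,ru$. By Newton's theorem, \eqref{hartree} becomes
\begin{equation}\label{radial}
Dw=(h+\Phi)w,\qquad h=-\p_r^2-\frac2r,\qquad \Phi=G(|w|^2),
\end{equation}
where
$$
Gf(r)=\kappa\int_0^\infty\frac{f(s)\,ds}{\max(r,s)},\qquad \p_rGf(r)=-\frac{\kappa}{r^2}\int_0^rf(s)\,ds.
$$
The next statement is standard \cite{CG,Caz}.

\begin{proposition}
For every $w(0)\in H^1$, equation \eqref{radial} has a unique solution $w\in C(\R,H^1)\cap C^1(\R,H^{-1})$. It conserves
$$
\cM(w)=\|w\|_{L^2}^2,\qquad \cE(w)=\la w,hw\ra+\tfrac12\la |w|^2,G(|w|^2)\ra.
$$
\end{proposition}

If $\cM(w)\le1$, the total potential $V=\Phi-2/r$ satisfies
\begin{equation}\label{V}
-\frac3r\le V\le-\frac1r,\qquad \frac1{r^2}\le V_r\le\frac3{r^2}.
\end{equation}
The continuity equation shows that the time derivative of $\Phi$ is of short range:
\begin{equation}\label{Phit}
\Phi_t=-\kappa\int_r^\infty\frac{j(s)}{s^2}\,ds,\qquad j=2\Im(\bar ww_r).
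\end{equation}

\section{Stationary small ground states}

The spectrum of $h$ consists of $[0,\infty)$ and the simple eigenvalues $E_n=-n^{-2}$, $n\ge1$. The first normalized eigenfunction is $\phi=2re^{-r}$.

\begin{proposition}\label{bif}
For small $\mu$ there are a real function $q=q_\mu$ and a real number $\omega=\omega(\mu)$ such that
$$
hq+\mu G(q^2)q=\omega q,\qquad \la\phi,q\ra=1,\qquad q_0=\phi,\qquad \omega(0)=-1.
$$
The map $\mu\mapsto(e^{r/2}q_\mu,\omega(\mu))\in(H^2\cap H^1)\times\R$ is smooth.
\end{proposition}

\begin{proof}
The operator $1-\p_r^2$ is an isomorphism from $e^{-r/2}(H^2\cap H^1)$ onto $e^{-r/2}L^2$, and $2/r$ is relatively compact. Hence $h+1$ has index zero between these spaces. Its kernel is spanned by $\phi$ and its range is orthogonal to $\phi$. By Hardy's inequality, $q\mapsto G(q^2)q$ is a bounded cubic map between the same spaces. The Implicit Function Theorem applies to the pair $(q-\phi,\omega)\in\phi^\perp\times\R$.
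\end{proof}

The small ground states are
$$
Q_c=c\,q_{|c|^2},\qquad U_c(x)=\frac{Q_c(|x|)}{\sqrt{4\pi}\,|x|},\qquad c\in\C.
$$
The function $e^{-i\omega(|c|^2)t}U_c$ solves \eqref{hartree}. The functions $q$ and $\p_\mu q$ are $O(\min(r,e^{-r/2}))$, and their derivatives in $r$ are $O(e^{-r/2})$.

\section{Decomposition and modulation equations}

We decompose a small solution as
\begin{equation}\label{dec}
w(t)=Q_{c(t)}+v(t),\qquad c(t)=\la\phi,w(t)\ra,\qquad \la\phi,v(t)\ra=0,
\end{equation}
and we put
$$
Q=Q_{c(t)},\qquad \mu=|c(t)|^2,\qquad a=|c(0)|,\qquad \eps=\sup_{t\in\R}\|v(t)\|_{H^1}.
$$

\begin{proposition}\label{orbital}
If $a$ is small and $\|v(0)\|_{H^1}\le a$, then for all $t\in\R$,
$$
\|w(t)\|_{H^1}\le Ca,\qquad \eps\le C\|v(0)\|_{H^1},\qquad |\mu(t)-a^2|\le C(a^3\eps+\eps^2).
$$
\end{proposition}

\begin{proof}
The first bound follows from the conservation laws and Hardy's inequality. So \eqref{dec} is defined for all $t$, and $\eps\le Ca$. Let $\beta=a^3\eps+\eps^2$. Since $v\perp\phi$, we have $\cM(w)-\cM(Q)=O(\beta)$. Since $\p_\mu\cM(Q)=1+O(\mu)$, the parameter $\mu$ stays in an interval of length $O(\beta)$.

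Consider the function
$$
\Lambda(\mu)=\cE(w)-\cE(Q)-\omega(\mu)\big(\cM(w)-\cM(Q)\big).
$$
Its derivative is $-\omega'(\mu)(\cM(w)-\cM(Q))=O(\beta)$, so $\Lambda$ varies by $O(\beta^2)=O(a^2\eps^2)$ along the solution. On the other hand, $Q$ is a critical point of $\cE-\omega\cM$, which gives
$$
\Lambda=\la v,(h+1)v\ra+O(a^2\|v\|_{H^1}^2).
$$
The form $\la v,(h+1)v\ra$ is equivalent to $\|v\|^2_{H^1}$ on $\phi^\perp$. Hence $\eps^2\le C\|v(0)\|_{H^1}^2+Ca^2\eps^2$.
\end{proof}

From now on $a>0$ and $\eps/a$ are small, so that $|c(t)|$ is comparable with $a$. We measure the remainder locally by
$$
m(t)=\|v(t)\|_{L^2_{-3}},\qquad \ell(t)=\|v(t)\|_{H^1(0,3)}.
$$
Radial mass at a large distance acts on the ground state only through a potential that is constant near the nucleus. We separate this constant by writing $G_1f=Gf-(Gf)(1)$ and
$$
\gamma=G(|v|^2)(1),\qquad \Phi_0=\mu G(q^2)+\gamma,\qquad \Psi=G(2\Re\bar Qv)+G_1(|v|^2).
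$$
Then $\Phi=\Phi_0+\Psi$. The value $G_1f(r)$ depends only on $f$ on $(0,\max(1,r))$. Together with Hardy's inequality, this gives
\begin{equation}\label{G1}
|G_1(|v|^2)|\le C\min\{r^{-1}\la r\ra^7m^2,\ \eps\la r\ra^3m\},\qquad \|\Psi v\|_{L^2_{-6}}\le Cam^2.
\end{equation}

Let $\Omega=\omega(\mu)+\gamma$, define $\nu$ by $Dc=\Omega c+\nu$, and write $f^*=(c/\bar c)\bar f$. Then $cD\mu=\mu(\nu-\nu^*)$. Substitution of \eqref{dec} in \eqref{radial} gives
\begin{equation}\label{veq}
Dv=(h+\Phi)v+F,\qquad F=\Psi Q-\nu q-\mu(\nu-\nu^*)\p_\mu q.
\end{equation}
Since $\la\phi,\p_\mu q\ra=0$, projection on $\phi$ yields the modulation equation
\begin{equation}\label{mod}
Dc=\Omega c+\nu,\qquad \nu=\la\phi,\mu G(q^2)v+\Psi(Q+v)\ra.
\end{equation}
Let $\nu_1$ and $F_1$ be the parts of $\nu$ and $F$ that are real-linear in $v$, and let $\nu_2=\nu-\nu_1$, $F_2=F-F_1$. The leading quadratic term is
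$$
B=B(c,v)=G\big(\phi(\bar cv+c\bar v)\big)v+c\,G_1(|v|^2)\phi.
$$

\begin{proposition}\label{terms}
We have $F_1=L_1(\mu)v+L_2(\mu)v^*$, where $L_j(\mu):L^2_{-6}\to\cX$ are linear operators with real kernels, smooth in $\mu$, with $L_j(0)=0$. Moreover,
\begin{gather}
|\nu|\le Ca^2m,\qquad |\dot\mu|\le Ca^3m,\qquad |F|+\mathbf 1_{r\ge1}|F_r|\le Ca^2me^{-r/4},\label{F}\\
|\nu_2|+\|F_2\|_{\cX}+\|B\|_{\cX}\le Cam^2,\label{F2}\\
\|\Psi v+F_2-B+\nu_2\phi\|_{L^2_{-6}}\le C(a^3+\eps)m^2.\label{rest}
\end{gather}
\end{proposition}

\begin{proof}
The first claim follows from $G(2\Re\bar Qv)Q=\mu qG(q(v+v^*))$ and \eqref{veq}--\eqref{mod}. The bounds on $\nu$, $\dot\mu$, $F$, $\nu_2$, and $F_2$ follow from \eqref{G1}, the decay of $q$, and $m\le a$. Since $\la\phi,v\ra=0$, we have
$$
G(\phi v)(r)=\kappa\int_r^\infty(s^{-1}-r^{-1})\phi v\,ds\quad\text{and}\quad |G(\phi v)|\le Cme^{-r/2},
$$
which gives the bound on $B$. The function in \eqref{rest} equals
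$$
G\big(2(q-\phi)\Re\bar cv\big)v+G_1(|v|^2)v+\big(cG_1(|v|^2)-\nu_2\big)(q-\phi)-\mu(\nu_2-\nu_2^*)\p_\mu q.
$$
It is estimated by \eqref{G1} and $q-\phi=O(a^2)$.
\end{proof}

Our result is the following.

\begin{theorem}\label{main}
Let $\kappa=\pm1$. There are $\eta>0$ and $C>0$ with the following property. Let $u$ be a radial $H^1(\R^3)$ solution of \eqref{hartree} whose decomposition \eqref{dec} satisfies
$$
0<a=|c(0)|\le\eta,\qquad \|v(0)\|_{H^1}\le\eta a.
$$
Then
\begin{equation}\label{mainbound}
\sup_{t\in\R}\|v(t)\|_{H^1}\le C\|v(0)\|_{H^1},\qquad \int_\R\|v(t)\|^4_{H^1_{-2}}\,dt\le\frac{C}{a^2}\|v(0)\|^2_{H^1}.
\end{equation}
Write $c(t)=|c(t)|e^{-i\theta(t)}$. There is $a_+>0$ with $|a_+-a|\le C\|v(0)\|_{H^1}$ such that
$$
\lim_{t\to\infty}|c(t)|=a_+,\qquad \lim_{t\to\infty}\dot\theta(t)=\omega(a_+^2),\qquad \lim_{t\to\infty}e^{i\theta(t)}u(t)=U_{a_+}.
$$
The last limit holds weakly in $H^1(\R^3)$ and strongly in $L^p(\R^3)$ for $2<p<6$.
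\end{theorem}

\begin{remark}
The map $c\mapsto Q_c$ is Lipschitz. So the theorem covers all radial data with $\|u(0)-U_b\|_{H^1}\le\eta'|b|$ and $0<|b|\le\eta'$, for an absolute constant $\eta'>0$. Negative times are obtained by conjugation.
\end{remark}

\section{Spectral theory for the operator $h$}

We use some standard facts on the resolvent, which follow by commuting $h$ with the weights. For every $k\in\R$, the operator $(h-E)^{-1}:L^2_k\to H^1_k$ is meromorphic near the negative axis, with simple poles at the points $E_n$. For $E\le-2$, its norm is $O(|E|^{-1/2})$, and its norm as an operator on $L^2_k$ is $O(|E|^{-1})$.

Let $\varphi(r,E)$ be the solution of $h\varphi=E\varphi$ with $\varphi(0,E)=0$ and $\varphi_r(0,E)=1$. Differentiation in $r$ shows that
\begin{equation}\label{sonin}
\varphi_r^2+\left(E+\frac2r\right)\varphi^2=1-2\int_0^r\frac{\varphi^2}{s^2}\,ds.
\end{equation}
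For $E\in[\frac14,2]$, this gives $|\varphi|+|\varphi_r|\le C$. The same energy estimate for the derivatives in $E$ gives $|\p_E^k\varphi|\le C_k\la r\ra^k$.

The interaction of two excited states of energy $E$ with the ground state radiates at the energy $1+2E$. Its amplitude is
$$
\Gamma(E)=\int_0^\infty\varphi(r,1+2E)\,G\big(\phi\,\varphi(\cdot,E)\big)(r)\,\varphi(r,E)\,dr.
$$

\begin{proposition}\label{fgr}
We have $\Gamma(E_n)\ne0$ for all $n\ge2$, and $\Gamma(0)\ne0$.
\end{proposition}

\begin{proof}
Put $\lambda=1+E$, $\varphi=\varphi(\cdot,E)$, $\psi=\varphi(\cdot,1+2E)$, and
$$
P=\frac{3}{\lambda r}\left(\Big(\frac1r-1\Big)\varphi-\varphi'\right),\qquad W=\int_0^r\varphi\psi\,ds=\frac{\varphi'\psi-\varphi\psi'}{\lambda}.
$$
The Wronskian of $\phi$ and $\varphi$ gives $\int_0^r\phi\varphi\,ds=\frac23r^2e^{-r}P$. Integrating by parts, we obtain
$$
\Gamma(E)=\frac{2\kappa}3I,\qquad I=\int_0^\infty e^{-r}PW\,dr.
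$$

\emph{The case $E=E_2$.} Here $\varphi=r(1-r/2)e^{-r/2}$ and $P=re^{-r/2}$. Therefore
$$
I=\tfrac49I_1+\tfrac49I_2-\tfrac13I_3,\qquad I_k=\int_0^\infty r^ke^{-2r}\psi\,dr.
$$
The equation for $\psi$ gives $\frac92I_k=(4k-2)I_{k-1}-k(k-1)I_{k-2}$ for $k\ge1$. So $I_1=\frac49I_0$, $I_2=\frac4{27}I_0$, $I_3=-\frac{64}{243}I_0$, and $I=\frac{256}{729}I_0$. If $I_0$ vanished, all $I_k$ would vanish, and so would $\psi$. Hence $I\ne0$.

In the remaining cases $-\frac19\le E\le0$, and we show that $I>0$.

\emph{Step 1: bounds near the origin.} The Taylor coefficients of $\varphi(r,1)$ satisfy $k(k+1)b_{k+1}=-2b_k-b_{k-1}$. Thus
$$
(b_1,\dots,b_6)=\left(1,-1,\tfrac16,\tfrac1{18},-\tfrac1{72},-\tfrac1{1080}\right),
$$
and by induction $|b_k|\le5^{5-k}/72$ for $k\ge5$. Summing the geometric series, we find
$$
\varphi(r,1)\ge r\left(1-r+\frac{r^2}6+\frac{r^3}{36}\right)>0,\qquad 0<r\le1.4.
$$
By Sturm's comparison theorem, $\varphi$ and $\psi$ obey the same bound. Consequently,
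$$
W(1)\ge\int_0^1r^2\Big(1-r+\frac{r^2}{6}\Big)^2dr>0.0484.
$$
Also $\int_0^1(1-r+r^2/6)^2dr=\frac{11}{30}$. So for $r\ge1$ the expression \eqref{sonin} is at most $\frac4{15}$, both for $\varphi$ and for $\psi$. It follows that
\begin{equation}\label{slope}
|\varphi'|,\ |\psi'|\le\sqrt{4/15},\qquad r\ge1.
\end{equation}
In the region where $E+2/r<0$, we have used that the eigenfunction $|\varphi|$ is convex and tends to zero, so that $|\varphi'|$ decreases.

\emph{Step 2: the sign of $W$.} Let $r_1<r_2$ and $\rho_1<\rho_2$ be the first two positive zeros of $\varphi$ and $\psi$, respectively. Comparison with $\varphi(\cdot,E_2)$ and with $\varphi(r,0)=\sqrt{r/2}\,J_1(\sqrt{8r})$ gives
$$
1.4<\rho_1<r_1\le2,\qquad r_2>\max(\rho_2,6).
$$
Consecutive positive zeros of $\psi$ are at least $\pi(1+2/1.4)^{-1/2}>2$ apart, so $\rho_2>3.4$. The function $W$ increases on $[0,\rho_1]$ and on $[r_1,\rho_2]$. By \eqref{slope}, it decreases on $[\rho_1,r_1]$ by at most $\frac4{15}\cdot\frac16(0.6)^3=0.0096$. Hence
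$$
W\ge0\ \text{ on }[0,\rho_2],\qquad W\ge0.0388\ \text{ on }[1,3].
$$
Suppose that $\rho_2<4.5$. Then $\varphi<0<\psi$ on $(\rho_2,4.5]$, and $W$ decreases there. On this interval $1+2E+2/r<(1.3)^2$, and its length is less than $1.1$. At $r=4.5$, Sturm's comparison with a sine and with $\varphi(\cdot,E_2)$ gives
$$
\frac{\psi'}{\psi}\ge1.3\cot(1.43)>0.18,\qquad \frac{\varphi'}{\varphi}\le\frac1r+\frac1{r-2}-\frac12<0.13.
$$
So $W(4.5)>0$. In all cases, $W\ge0$ on $[0,4.5]$.

\emph{Step 3: the sign of $P$.} The function $y=rP$ solves $y''+(E+2/r-2/r^2)y=0$ with $y\sim r^2$ at the origin. For $E=0$, the function $P$ equals
$$
P_0=r\sum_{k\ge0}\frac{6(-2r)^k}{k!\,(k+3)!}.
$$
This is a multiple of $r^{-1/2}J_3(\sqrt{8r})$, and it is positive on $(0,4.5]$ because $J_3>0$ on $(0,6]$. By comparison, $P\ge P_0$ on this interval. The series is alternating, so
$$
\int_1^3e^{-r}P\,dr\ge\int_1^3e^{-r}\left(r-\frac{r^2}2+\frac{r^3}{10}-\frac{r^4}{90}\right)dr=\frac{17}{45e}+\frac{16}{15e^3}>0.192.
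$$
Together with Step 2, this gives $\int_0^{4.5}e^{-r}PW\,dr>0.0074$.

\emph{Step 4: the tail.} Recall that $\lambda\ge\frac89$. For $4.5\le r\le9$, put $z=E+2/r\ge1/r$. By \eqref{sonin} and the Cauchy--Schwarz inequality,
$$
|P|\le\frac3{\lambda r}\left(\frac4{15}\cdot\frac{\lambda+r^{-2}}{z}\right)^{1/2},\qquad |W|\le\frac4{15\lambda\sqrt z}.
$$
So $|PW|\le0.51$, and this interval contributes at most $0.51e^{-4.5}<0.0057$.

For $r\ge9$, \eqref{sonin} and \eqref{slope} give $|\varphi|\le\sqrt{4/15}\,(r-1.4)$ and $|\psi|\le\sqrt{4/15}\sqrt{9/7}$. Hence $|P|\le1.75$ and $|W|\le0.3r$. This interval contributes at most $5.3e^{-9}<0.0007$.

Altogether, $I>0.0074-0.0057-0.0007>0$.
\end{proof}

Fix a real function $\chi_0\in C_c^\infty(\frac14,2)$ that equals $1$ near $[\frac12,1]$, and define
$$
\cT g=\int_0^\infty\chi_0(D)\varphi(r,D)g(\cdot,r)\,dr.
$$
The bounds on $\p_E^k\varphi$ show that $\cT$ is a convolution in time with a rapidly decreasing kernel taking values in the dual of $\cX$.

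\begin{proposition}\label{liouville}
Let $v$ solve $Dv=hv$ and satisfy
$$
\int_\R\la t\ra^{-4}\|v\|^4_{H^1_{-2}}\,dt<\infty,\qquad \la\phi,v\ra=0,\qquad \cT B(e^{it},v)=0.
$$
If the time spectrum of $v$ lies in $(-\infty,0]$, then $v=0$.
\end{proposition}

\begin{proof}
Write $\varphi_n=\varphi(\cdot,E_n)$. The component of $v$ along $\varphi_n$ is $z_ne^{-iE_nt}\varphi_n$ with a constant $z_n$, and $z_1=0$. After the first $N$ components are subtracted, the resolvent reduced by these eigenfunctions shows that the rest has no time spectrum in $(-\infty,E_{N+1})$. In particular, the spectrum of $v$ lies in $[-\frac14,0]$.

The two terms of $B(e^{it},v)$ that contain the factor $e^{it}$ therefore have spectrum in $[-\frac54,-\frac34]$, and $\cT$ annihilates them. We are left with
$$
\cT\big(e^{-it}G(\phi v)v\big)=0.
$$
Suppose that some $z_n$ is nonzero, and take the least such $n$. Then the left-hand side is the sum of $z_n^2\Gamma(E_n)e^{-i(1+2E_n)t}$ and a function with spectrum in $[1+E_n+E_{n+1},1]$. This contradicts Proposition \ref{fgr}.

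Hence the spectrum of $v$ is contained in $\{0\}$, and $v$ is a polynomial in $t$. The integrability condition forces it to be constant, so $v=z\varphi(\cdot,0)$. Then $z^2\Gamma(0)=0$, and $z=0$.
\end{proof}

\section{Estimates for the remainder}

\subsection{Preliminaries}

To work with finite quantities, we introduce the weight $\tau(t)=\la t/T\ra^{-1}$, where $T\ge T_0$ and $T_0$ is an absolute constant fixed below. No constant will depend on $T$. We have
\begin{equation}\label{tau}
\tau(t)\le C\la s/T\ra\tau(t-s),\qquad \|\tau\|_{L^2}\le CT^{1/2},\qquad \|\dot\tau\|_{L^2}\le CT^{-1/2}.
\end{equation}
Let $L^p_T=L^p(\R,\tau^2dt)$, while $L^p_t$ denotes the unweighted space. The quantity to be controlled is
$$
A=\|\ell\|_{L^4_T}+\eps.
$$

By a \emph{cutoff} we mean a real smooth function $\chi$ with $\chi'\in C_c^\infty(\R)$ and with support in $[\delta,\infty)$ for some $\delta>0$. If $k$ is the convolution kernel of $\chi(D)$, then $sk(s)$ is a Schwartz function, and
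\begin{equation}\label{commid}
[\chi(D),b]g(t)=-\int_0^1\int_\R sk(s)\,\dot b(t-\sigma s)\,g(t-s)\,ds\,d\sigma.
\end{equation}
Let $g$ take values in a Hilbert space, and let $b(t)$ be a family of operators. By \eqref{tau} and Minkowski's inequality,
\begin{equation}\label{comm}
\big\|[\chi(D),b](\tau g)\big\|_{L^2_t}\le C_\chi\sup_{s\in\R}\la s\ra^{-1}\big\|\dot b\,g(\cdot+s)\big\|_{L^2_T}.
\end{equation}

\subsection{Morawetz estimates}

A radial wave in an attractive Coulomb field has to pass near the origin, either in the past or in the future. Hence $\ell$ should control $v$ at distance $R$ after averaging over a time of order $R^{3/2}$. To state this, let $d_y(r)=v(r+y)-v(r)$ and
\begin{gather*}
M_R=\int e^{-r/R}|v|^2dr,\qquad K_R=\int e^{-r/R}|v_r|^2dr,\\
J_R=R^{-2}M_R+\sup_{0\le y\le1}\int\zeta(r)e^{-r/R}|d_y|^2dr.
\end{gather*}

\begin{lemma}\label{morawetz}
We have
\begin{equation}\label{loc}
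\|v\|_{L^4_TL^2_{-2}}\le CA,\qquad \|\dot\gamma\|_{L^4_T}\le C\eps A.
\end{equation}
For all dyadic $R\ge1$ and all $s\in\R$,
\begin{align}
\big\|K_R^{1/2}M_R^{1/2}(\cdot+s)\big\|_{L^2_T}&\le C\la s\ra R^{3/2}A^2,\label{KM}\\
\big\|K_R^{1/2}J_R^{1/2}(\cdot+s)\big\|_{L^2_T}&\le C\la s\ra R^{5/4}A^2.\label{KJ}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{veq} implies the local mass law
\begin{equation}\label{mass}
\p_t|v|^2=-2\p_r\Im(\bar vv_r)+2\Im(\bar vF).
\end{equation}
For a smooth decaying weight $b$ that vanishes on $(0,1)$, it also implies
\begin{align*}
\frac d{dt}\int b\Im(\bar vv_r)\,dr={}&\int\Big(2b'|v_r|^2-\tfrac12b'''|v|^2-bV_r|v|^2\Big)dr\\
&-\Re\int\bar v\,(2bF_r+b'F)\,dr.
\end{align*}
Both identities are justified by mollification in $r$. Take $b=\zeta(r)e^{-r/(2R)}$, and set
\begin{gather*}
\Pi_R=\int b\Im(\bar vv_r)\,dr,\qquad N_R=R^{-1}K_R+R^{-2}M_R,\\
N_R^+=\ell^2+a^2m^2+\int e^{-r/(2R)}\big(R^{-1}|v_r|^2+\la r\ra^{-2}|v|^2\big)dr.
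\end{gather*}
Then $N_R\le CN_R^+$. For $r\ge2$, the terms $2b'|v_r|^2$ and $-bV_r|v|^2$ are both negative, by \eqref{V}. Using \eqref{F}, we get
\begin{equation}\label{mor}
N_R^+\le-\dot\Pi_R+C(\ell^2+a^2m^2)+CR^{-1}N_{2R},\qquad |\Pi_R|\le CR^{3/2}N_{2R}.
\end{equation}

Let $R_0$ be a large power of two, and let $T_0=R_0^4$. Define
$$
T_R=R_0R^{3/2},\qquad k_R(s)=\frac{e^{-|s|/T_R}}{2T_R},\qquad n_R=k_R*N_R^+.
$$
Consider first $R_0\le R\le T^{1/2}$. Then $T_R\le T$, so convolution with $k_R$ is uniformly bounded on $L^2_T$. Since $|k_R'|=k_R/T_R$ and $k_R\le2^{3/2}k_{2R}$, convolution of \eqref{mor} with $k_R$ gives
$$
n_R\le Ck_R*(\ell^2+a^2m^2)+CR_0^{-1}k_{2R}*N_{2R}.
$$
Fix $R_0$ so large that the last term is at most $\frac12n_{2R}$. For the largest admissible $R$, we use instead $N_{2R}\le\eps^2/R$, which bounds the norm of that term in $L^2_T$ by $C\eps^2$. Downward induction in $R$ yields
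\begin{equation}\label{nR}
\|n_R\|_{L^2_T}\le C\big(A^2+a^2\|m\|^2_{L^4_T}\big).
\end{equation}

Next we pass from averages to individual times by means of the inequality
$$
g\le k_R*g+T_R\,k_R*|\dot g|.
$$
For $g=M_R$ we have $g\le CR^2N_R^+$, and \eqref{mass} gives $|\dot g|\le CR^{1/2}N_R^+$. Now let $g=\int\zeta e^{-r/R}|d_y|^2dr$, so that $g\le CK_R\le CRN_R^+$. The function $d_y$ solves \eqref{veq} with $F$ replaced by
$$
\big(V(r+y)-V(r)\big)v(r+y)+F(r+y)-F(r).
$$
Its mass law and \eqref{V} give
$$
|\dot g|\le C\Big(\ell^2+R^{-1}K_R+\int e^{-r/R}\la r\ra^{-2}|v|^2dr+a^2m^2\Big)\le CN_R^+.
$$
We conclude that
\begin{equation}\label{ptw}
M_R\le CR^2n_R,\qquad J_R\le CR^{3/2}n_R.
\end{equation}

For $R>T^{1/2}$, the quantities $M_R$, $K_R$, $J_R$ are $O(\eps^2)$, so their norms in $L^2_T$ are $O(\eps^2R)$. Since
$$
m^2\le\|v\|^2_{L^2_{-2}}\le C\sum_{R\ge R_0}R^{-4}M_R,
$$
the first bound in \eqref{loc} follows from \eqref{nR} and \eqref{ptw} for small $a$. In particular, $\|n_R\|_{L^2_T}\le CA^2$.

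The trivial bounds prove \eqref{KM} and \eqref{KJ} for $R>T^{1/2}$, and the case $R<R_0$ follows from the case $R=R_0$. For the other values of $R$, divide the time axis into intervals $I$ of length $T_R$. On each of them, $\tau$, $n_R$, and $n_R(\cdot+s)$ vary by a bounded factor, and $\int_IK_R\,dt\le CR\int_In_R\,dt$. Therefore
$$
\int\tau^2K_R\,n_R(\cdot+s)\,dt\le CR\int\tau^2n_R\,n_R(\cdot+s)\,dt\le CR\la s\ra A^4.
$$
Now \eqref{KM} and \eqref{KJ} follow from \eqref{ptw}.

Finally, \eqref{mass} gives $|\dot\gamma|\le C\sum_{R\ge1}R^{-2}(K_RM_R)^{1/2}+Cm^2$. Hence $|\dot\gamma|\le C\eps^2$ and $\|\dot\gamma\|_{L^2_T}\le CA^2$. Interpolation gives the second bound in \eqref{loc}.
\end{proof}

\subsection{Mizumachi estimates}

Let $\chi$ be a cutoff. Constants in this subsection may depend on $\chi$. The long-range potential is not treated as a source; only its commutator with $\chi(D)$ is. Put
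$$
\cC g=[\chi(D),\Phi](\tau g),\qquad v^\flat(r)=\int_0^1v(r+y)\,dy,\qquad v^\sharp=v-v^\flat.
$$

\begin{lemma}\label{far}
We have $\|\cC v\|_{L^1_r(0,2;L^2_t)}\le CaA^2$. For all dyadic $\rho\ge2$,
$$
\|\cC v^\sharp\|_{L^1_r(\rho,\infty;L^2_t)}+\|\p_r\cC v^\flat\|_{L^1_r(\rho,\infty;L^2_t)}\le Ca\rho^{-1/4}A^2.
$$
\end{lemma}

\begin{proof}
Let $I_R=(R,2R)$ with $R\ge2$. The phase of $Q$ does not depend on $r$, so $j=2\Im(\bar wv_r+\bar vQ_r)$. Hardy's inequality and the decay of $Q_r$ give $\int_{I_R}|j|\,dr\le CaK_R^{1/2}$. By \eqref{Phit},
\begin{equation}\label{Phitb}
\sup_{r\ge R}|\Phi_t|\le Ca\sum_{R'\ge R}(R')^{-2}K_{R'}^{1/2}.
\end{equation}
Since $v^\flat_r=d_1$ and $v^\sharp=-\int_0^1d_y\,dy$, we have
$$
\|v^\sharp\|_{L^2(I_R)}+\|v_r^\flat\|_{L^2(I_R)}\le CJ_{R'}^{1/2},\qquad R'\ge R.
$$
Estimates \eqref{comm}, \eqref{KJ}, and \eqref{Phitb} now show that
\begin{equation}\label{shell}
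\|\cC v^\sharp\|_{L^2(\R\times I_R)}+\|\cC v^\flat_r\|_{L^2(\R\times I_R)}\le CaR^{-3/4}A^2.
\end{equation}

The remaining part of $\p_r\cC v^\flat$ is $[\chi(D),\Phi_r](\tau v^\flat)$, and $\Phi_{rt}=\kappa j/r^2$. The one-dimensional Sobolev inequality gives
$$
\|v^\sharp\|^2_{L^\infty(I_R)}+\|v^\flat\|^2_{L^\infty(I_R)}\le C\eps J_R^{1/2},\qquad \|v^\flat\|_{L^\infty(I_R)}\le CRJ_R^{1/2}.
$$
We use the first bound for the part $2\Im(\bar vv_r)$ of $j$, and the second for the parts containing $Q$, which decay exponentially. The result is
$$
\|j(t)v^\flat(t+s)\|_{L^2(I_R)}\le CaK_R^{1/2}(t)\big(J_R^{1/2}(t)+J_R^{1/2}(t+s)\big).
$$
By \eqref{comm} and \eqref{KJ}, this part also obeys \eqref{shell}. The passage from $L^2(I_R)$ to $L^1(I_R)$ costs a factor $R^{1/2}$. Summation over $R\ge\rho$ proves the second claim.

For $r<2$, Hardy's inequality gives $\int_r^2s^{-2}|j|\,ds\le Ca\ell/r$. Hence
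$$
\|\Phi_t(t)v(t+s)\|_{L^2(0,2)}\le Ca\,\ell(t)\ell(t+s)+Ca\sum_{R\ge2}R^{-2}K_R^{1/2}(t)M_R^{1/2}(t+s).
$$
The first claim follows from \eqref{comm} and \eqref{KM}.
\end{proof}

We now estimate the positive frequency parts of $v$ and $v^*$. Put
\begin{gather*}
f=\chi(D)(\tau v),\qquad g=\chi(D)(\tau v^*),\qquad X=\|f\|_{L^2_tL^2_{-6}}+\|g\|_{L^2_tL^2_{-6}},\\
Y(\rho)=\sup_{r>\rho}\big(\|f(\cdot,r)\|_{L^2_t}+\|f_r(\cdot,r)\|_{L^2_t}\big).
\end{gather*}

\begin{lemma}\label{mizumachi}
If $a$ is small enough, depending on $\chi$, then for all dyadic $\rho\ge2$,
\begin{equation}\label{miz}
X+Y(0)\le C(\eps+aA^2),\qquad Y(\rho)\le C(\eps+a\rho^{-1/4}A^2).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the linear terms.} Let $b(t)$ be one of the operators $L_j(\mu)$ from $L^2_{-6}$ to $\cX$, or multiplication by $\Phi_0$ or $\Omega+1$ on $L^2_{-6}$. Then $\|b\|\le Ca^2$ and $\|\dot b\|\le C(|\dot\mu|+|\dot\gamma|)$. By \eqref{F} and \eqref{loc}, the norm of $\|\dot b\|$ in $L^4_T$ is at most $C(a^3+\eps)A$. So \eqref{comm} gives, in the corresponding target space,
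\begin{equation}\label{slow}
\|\chi(D)(\tau bv)\|_{L^2_t}+\|\chi(D)(\tau bv^*)\|_{L^2_t}\le Ca^2X+C(a^3+\eps)A^2.
\end{equation}
Since $F_1^*=L_1v^*+L_2v$, it follows from \eqref{slow} and \eqref{F2} that
\begin{equation}\label{chiF}
\|\chi(D)(\tau F)\|_{L^2_t\cX}+\|\chi(D)(\tau F^*)\|_{L^2_t\cX}\le C(a^2X+aA^2).
\end{equation}

\emph{Step 2: the estimate for $g$.} Equations \eqref{veq} and \eqref{mod} give
$$
(D+h+2)v^*=(2\Omega+2-\Phi_0)v^*+\big(2\Re(\nu/c)-\Psi\big)v^*-F^*.
$$
The middle term is $O(am^2)$ in $L^2_{-6}$. The operator $(E+h+2)^{-1}$ is uniformly bounded on $L^2_{-6}$ for $E\ge0$. We multiply by $\tau$, apply $\chi(D)$, and use Plancherel's theorem with \eqref{tau}, \eqref{slow}, and \eqref{chiF}. This gives
\begin{equation}\label{gest}
\|g\|_{L^2_tL^2_{-6}}\le C(\eps+a^2X+aA^2).
\end{equation}

\emph{Step 3: the estimate for $f$.} The function $f\in L^2_tH^1$ solves
$$
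f_{rr}+Df=Vf+S,\qquad S=i\chi(D)(\dot\tau v)+\chi(D)(\tau F)+\cC v.
$$
The right-hand side belongs to $L^2_{t,r}$. So for almost every $E$, the Fourier transform $\hat f(E,\cdot)$ is in $H^2$, and $|\hat f_r|^2+E|\hat f|^2$ tends to zero as $r\to\infty$. Integrating the derivative of this expression in $r$ and $E$, we obtain
$$
Z(r):=\|f_r\|^2_{L^2_t}+\|D^{1/2}f\|^2_{L^2_t}=-2\Re\int_r^\infty\la f_r,Vf+S\ra_{L^2_t}\,ds.
$$
In particular, $Z$ is bounded. Integrate by parts in the term with $V$. The boundary term is nonpositive by \eqref{V}, so for $r>\rho$,
$$
Z(r)\le3\int_r^\infty\frac{\|f(s)\|^2_{L^2_t}}{s^2}\,ds+2\Sigma(\rho),\qquad \Sigma(\rho)=\sup_{r>\rho}\left|\int_r^\infty\la f_r,S\ra_{L^2_t}\,ds\right|.
$$
We have $\delta\|f\|^2_{L^2_t}\le Z$. Gronwall's inequality gives $Z(r)\le C\Sigma(\rho)$ for $r>\max(\rho,\frac16)$. If $\rho=0$, we also use $\|f(s)\|^2_{L^2_t}\le s^2\sup Z$, which bounds the contribution of $(0,\frac16)$ by $\frac12\sup Z$. Thus
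$$
Y(\rho)^2\le C\Sigma(\rho)\qquad\text{for }\rho=0\text{ and for }\rho\ge2.
$$

By \eqref{tau}, the first term of $S$ contributes to $\Sigma$ at most
$$
C\|\tau v_r\|_{L^2_{t,r}}\|\dot\tau v\|_{L^2_{t,r}}\le C\eps^2.
$$
By \eqref{chiF}, the second contributes at most $CY(\rho)e^{-\rho/5}(a^2X+aA^2)$. In the third term we write $v=v^\sharp+v^\flat$ for $r>2$, and we integrate by parts in $r$ in the part with $v^\flat$. As $\cC v^\flat$ vanishes at infinity, the boundary term is controlled by the norm of $\p_r\cC v^\flat$ in $L^1_rL^2_t$. By Lemma \ref{far}, the third term contributes at most $CY(\rho)a\la\rho\ra^{-1/4}A^2$. Hence
$$
Y(\rho)\le C\eps+C\la\rho\ra^{-1/4}(a^2X+aA^2).
$$
Since $X\le CY(0)+\|g\|_{L^2_tL^2_{-6}}$, this bound and \eqref{gest} imply \eqref{miz} for small $a$.
\end{proof}

\subsection{Consequences}

The first corollary shows that $A$ can be measured in a norm without derivatives. The second bounds the quadratic source of radiation.

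\begin{corollary}\label{cor1}
Let $\chi\in C_c^\infty(0,\infty)$ be real. If $a$ is small, depending on $\chi$, then
\begin{equation}\label{pos}
\|\chi(D)v\|^2_{L^4_TH^1_{-2}}\le C_\chi\,\eps(\eps+aA^2).
\end{equation}
Moreover, for small $a$,
\begin{equation}\label{equiv}
\|v\|_{L^4_TH^1_{-2}}\le CA,\qquad A\le C\big(\|m\|_{L^4_T}+\eps\big).
\end{equation}
\end{corollary}

\begin{proof}
For any cutoff, \eqref{commid} shows that $\tau\chi(D)v-f$ is $O(\eps)$ in $L^2_tH^1$. So \eqref{miz} gives $\|\chi(D)v\|_{L^2_TH^1_{-2}}\le C(\eps+aA^2)$. Then \eqref{pos} follows by interpolation, provided that $\chi(D)v$ is $O(\eps)$ in $L^\infty_tH^1_{-2}$. This is clear if $\chi$ has compact support.

Now take $\chi(E)=\zeta(2E)$. By \eqref{veq},
$$
(1-\chi(D))v=(1-\chi(D))(h+3-D)^{-1}(3v-\Phi v-F).
$$
The $j$-th derivative of the symbol $(1-\chi(E))(h+3-E)^{-1}$ is $O(\la E\ra^{-1/2-j})$ as an operator from $L^2_{-k}$ to $H^1_{-k}$. Its kernel is therefore $O(|s|^{-1/2}\la s\ra^{-N})$ for every $N$. For $k=2,3$, we obtain
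$$
\|(1-\chi(D))v\|_{L^4_TH^1_{-k}}\le C\|v\|_{L^4_TL^2_{-k}},\qquad \|(1-\chi(D))v\|_{L^\infty_tH^1_{-k}}\le C\eps.
$$
The second bound shows that \eqref{pos} also holds for this $\chi$. The first bound, together with \eqref{pos} and \eqref{loc}, gives \eqref{equiv}.
\end{proof}

\begin{corollary}\label{cor2}
For small $a$ and all dyadic $\rho\ge2$,
$$
\|\cT B\|_{L^2_T}\le Ca\rho^{-1/4}A^2+C_\rho\big(\eps+(a^3+\eps)A^2\big).
$$
\end{corollary}

\begin{proof}
Let $f=\chi_0(D)(\tau v)$. Since $\Phi v+F=\Phi_0v+F_1+\Psi v+F_2$, estimates \eqref{rest}, \eqref{slow}, and \eqref{miz} give
$$
(D-h)f=\chi_0(D)\big(\tau(B-\nu_2\phi)\big)+S',\qquad \|S'\|_{L^2_tL^2_{-6}}\le C\big(\eps+(a^3+\eps)A^2\big).
$$
Take the Fourier transform in time, multiply by $\varphi(r,E)$, and integrate over $(0,\rho)$. On the left we get
$$
\varphi(\rho,E)\hat f_r(E,\rho)-\varphi_r(\rho,E)\hat f(E,\rho).
$$
Its norm in $L^2(dE)$ is at most $CY(\rho)$, with $C$ independent of $\rho$. By \eqref{F2}, the integral of the first term on the right can be extended to $(0,\infty)$ at the cost of $Cae^{-\rho/5}A^2$. The term with $\nu_2$ then vanishes, because $\la\phi,\varphi(\cdot,E)\ra=0$ for $E>0$. By \eqref{miz}, this proves the claimed bound for $\|\cT(\tau B)\|_{L^2_t}$. Finally, $\cT(\tau B)-\tau\cT B$ is $O(a\eps^2)$ in $L^2_t$, by \eqref{tau}.
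\end{proof}

\section{Proof of the main theorem}

\subsection{The integral bound}

We claim that if $a$ and $\eps/a$ are small enough, then
\begin{equation}\label{claim}
aA^2\le C\eps\qquad\text{for all }T\ge T_0.
\end{equation}
Once this is known, we let $T\to\infty$ and obtain \eqref{mainbound} from \eqref{equiv} and Proposition \ref{orbital}.

Suppose that the claim is false. Then there is a sequence of solutions and of values of $T$, indexed by $k$, along which
$$
a\to0,\qquad \frac{\eps}{a}\to0,\qquad \frac{\eps}{aA^2}\to0.
$$
We omit the index when no confusion can arise. In particular $\eps/A\to0$, so $\|m\|_{L^4_T}\ge A/C$ by \eqref{equiv}. Since $\rho$ is arbitrary in Corollary \ref{cor2}, we have $\|\cT B\|_{L^2_T}=o(aA^2)$.

Choose real functions $\chi_i\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/i,i]$. By \eqref{pos}, we can let $i_k\to\infty$ so slowly that
$$
e_k(t)=a^{-2}|\cT B(t)|^2+\sum_{1\le i\le i_k}\|\chi_i(D)v(t)\|^4_{H^1_{-2}}
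$$
satisfies $\int\tau^2e_k\,dt\le\eta_k^2A^4$, where $0<\eta_k\to0$.

Let $\sigma(s)=\la s\ra^{-4}$. Convolution with $\sigma$ is uniformly bounded on $L^1_T$. By \eqref{equiv}, for a small fixed $\delta_0>0$ and all large $k$, the function
$$
\int_{-1}^1m^4(t+s)\,ds-\delta_0\big(\sigma*\|v\|^4_{H^1_{-2}}\big)(t)-\eta_k^{-1}(\sigma*e_k)(t)
$$
has a positive integral against $\tau^2dt$. So it is positive at some time $t_k$. By gauge invariance we may assume that $c(t_k)>0$. Define $\alpha_k>0$, $v_k$, and $c_k$ by
$$
\alpha_k^4=\int_{-1}^1m^4(t_k+s)\,ds,\qquad v_k(t)=\frac{v(t_k+t)}{\alpha_k},\qquad c_k(t)=\frac{c(t_k+t)}{a}.
$$
Then
$$
\int_{-1}^1\|v_k\|^4_{L^2_{-3}}dt=1,\qquad \int_\R\sigma\|v_k\|^4_{H^1_{-2}}dt\le\frac1{\delta_0},
$$
and for every fixed $i$,
\begin{equation}\label{small}
\int_\R\sigma\Big(|\cT B(c_k,v_k)|^2+\|\chi_i(D)v_k\|^4_{H^1_{-2}}\Big)dt\to0.
\end{equation}

By Proposition \ref{orbital} and \eqref{mod}, the functions $c_k$ are uniformly bounded and converge to $e^{it}$ locally uniformly. By \eqref{veq} and \eqref{F},
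$$
\|(D-h)v_k\|_{L^2_{-2}}\le Ca^2\|v_k\|_{L^2_{-2}}.
$$
The embedding $H^1_{-2}\subset L^2_{-3}$ is compact. By the Aubin--Lions lemma, a subsequence of $v_k$ converges in $L^4_{\rm loc}(\R,L^2_{-3})$ to a nonzero solution $v_\infty$ of $Dv_\infty=hv_\infty$. This solution is orthogonal to $\phi$ and belongs to $L^4(\R,\sigma dt;H^1_{-2})$.

The kernels of $\cT$ and $\chi_i(D)$ decrease rapidly, and $B$ is continuous from $\C\times(L^2_{-3}\cap\phi^\perp)$ to $\cX$. We can therefore pass to the limit in \eqref{small}. This gives $\cT B(e^{it},v_\infty)=0$ and $\chi_i(D)v_\infty=0$ for all $i$. Proposition \ref{liouville} now implies that $v_\infty=0$, a contradiction. This proves \eqref{claim} and \eqref{mainbound}.

\subsection{Convergence of the parameters}

By \eqref{mass}, the function $m^2$ is Lipschitz, and by \eqref{mainbound} it is square integrable. Hence $m(t)\to0$, and $v(t)\to0$ weakly in $H^1$. It follows that $\int r^{-1}|v|^2dr$, $\gamma$, $\nu$, and $\dot\mu$ tend to zero, and that
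\begin{equation}\label{split}
\cE(w)=\cE(Q)+\|v_r(t)\|^2_{L^2}+o(1).
\end{equation}
Choose times $s_k\in[k,k+1]$ with $\|v(s_k)\|_{H^1_{-2}}\to0$. Since $\p_\mu\cE(Q)=-1+O(\mu)$ and $\dot\mu\to0$, the convergence of $\mu(t)$ will follow once we show that $\|v_r(s_k)\|_{L^2}$ converges.

Extend $\zeta w$ by zero to $r\in\R$, and let $p=-i\p_r$. For $\delta>0$, put
$$
y=\p_r(\zeta w),\qquad y_\pm=\zeta(\pm p/\delta)y.
$$
Then $\|y-y_+-y_-\|_{L^2(\R)}\le2\delta$. With $\tilde V=\zeta(2r)V$, we have $Dy_\pm=(p^2+\tilde V)y_\pm+g_\pm$, where
$$
g_\pm=[\zeta(\pm p/\delta),\tilde V]y+\zeta(\pm p/\delta)\big(\tilde V_r\zeta w+\p_r(2\zeta'w_r+\zeta''w)\big).
$$
We use $|\tilde V_r|\le C\la r\ra^{-2}$, formula \eqref{commid} in the variable $r$, and the fact that the kernel of $\zeta(\pm p/\delta)$ is smooth and rapidly decreasing away from the origin. They give $\|g_\pm\|_{L^2(\rho,\infty)}\le C_\delta\rho^{-2}$ for $\rho\ge3$.

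Write $\|g\|_\rho^2=\int\zeta(r/\rho)|g|^2dr$. For $\rho=\rho(t)\ge3$ and $\xi=\sqrt{\zeta'(r/\rho)}$,
$$
\frac d{dt}\|y_\pm\|^2_{\rho(t)}=\frac1\rho\Big\la\xi y_\pm,\Big(2p-\frac{r\dot\rho}{\rho}\Big)\xi y_\pm\Big\ra+O_\delta(\rho^{-2}).
$$
Take $\dot\rho=\pm\delta/2$, so that $|r\dot\rho/\rho|\le\delta$ on the support of $\xi$. The part of $\xi y_\pm$ with $\pm p\le\delta/2$ is $O_\delta(\rho^{-2})$ in $H^1(\R)$. Hence
$$
\pm\frac d{dt}\|y_\pm\|_{\rho(t)}^2\ge-C_\delta\rho^{-2}.
$$
To justify this computation, one inserts a smooth restriction to $|p|\le N$ and lets $N\to\infty$; the constants do not depend on $N$. Integration in time gives, for $R\ge3$ and $t'\ge t\ge0$,
$$
\|y_+(t')\|_R^2\ge\|y_+(t)\|^2_R-\frac{C_\delta}R,\qquad \|y_-(t)\|_R^2\le\|y_-(0)\|^2_{R+\delta t/2}+\frac{C_\delta}R.
$$
The term $\|y_-(0)\|_{R+\delta t/2}$ tends to zero as $t\to\infty$. For fixed $R$, the choice of $s_k$ gives
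$$
\|v_r(s_k)\|_{L^2}=\|y(s_k)\|_R+O(e^{-R/2})+o(1).
$$
So the upper and lower limits of $\|v_r(s_k)\|_{L^2}$ differ by at most $C\delta+C_\delta R^{-1/2}$. Letting $R\to\infty$ and then $\delta\to0$, we see that they are equal.

By \eqref{split}, $|c(t)|$ converges to a limit $a_+$. Proposition \ref{orbital} gives $a_+>0$ and $|a_+-a|\le C\|v(0)\|_{H^1}$. By \eqref{mod},
$$
\dot\theta=\omega(\mu)+\gamma+\Re(\nu/c)\to\omega(a_+^2).
$$
Finally, $e^{i\theta}w=Q_{|c|}+e^{i\theta}v$ converges weakly in $H^1$ to $Q_{a_+}$. The radial subspace of $H^1(\R^3)$ is compactly embedded in $L^p(\R^3)$ for $2<p<6$, so $e^{i\theta}u\to U_{a_+}$ in these spaces. This proves Theorem \ref{main}. \qed

\end{document}
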